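\documentclass[11pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\Ff}{\mathfrak{f}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fu}{\mathfrak{u}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
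\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[An effective Darmon--Granville theorem]{An effective Darmon--Granville theorem \\ for signature $(r,r,p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\ge5$ be a prime. We show that there is an effectively computable constant $C=C(r)$ such that, for every prime $p>C$, the coprime integer solutions of the generalized Fermat equation
$$x^r+y^r=z^p$$
satisfy $\max(|x|,|y|)\le\exp\exp(p^C)$. The same bound holds for $x^r+y^r=dz^p$, uniformly in all $d$ having no prime factor congruent to $1$ modulo~$r$. We impose no congruence condition on the solutions and no regularity condition on~$p$.

The proof exploits the trivial solution $(1,0,1)$, which is the obstruction to the modular method. By a Golod--Shafarevich argument that keeps track of complex conjugation, we lift any solution to coverings of unbounded degree, over one number field, in which the trivial solution splits completely. An auxiliary function on these coverings then bounds the height.
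\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the generalized Fermat equation
\begin{equation}\label{E:rrp}
x^r+y^r=dz^p,
\end{equation}
where $r\ge5$ is a fixed prime, $d$ is a positive integer and the prime $p$ varies. We call an integer solution $(a,b,c)$ \emph{primitive} if $\gcd(a,b)=1$. Darmon and Granville~\cite{DG} proved that for each $p$ there are finitely many primitive solutions. Their proof rests on Faltings' theorem, so it gives no bound for the size of the solutions and no way of listing them.

Most work on~\eqref{E:rrp} follows the modular method and Darmon's program~\cite{Darmon}. It has been successful for suitable coefficients: Billerey, Chen, Dieulefait and Freitas~\cite{BCDF2} solved $x^7+y^7=3z^n$ for all $n\ge2$, and Freitas~\cite{Freitas} has treated infinitely many $d$ for each $r\ge11$ and large~$p$. For $d=1$, the results obtained in this way cover only solutions satisfying local conditions~\cite{BCDF1,BCDF2,BCDF3}. The reason is the trivial solution $(1,0,1)$, whose Frey variety gives a Hilbert newform that cannot be eliminated. For $r=7$ it is shown in~\cite{BCDF2} that the Cartan case of Darmon's big image conjecture would remove this obstruction. Chabauty's method has settled some small pairs $(r,p)$ by computation~\cite{DS,Stoll}.

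We make the theorem of Darmon and Granville effective for every $r\ge5$ and all large~$p$.

\begin{theorem}\label{T:main}
Let $r\ge5$ be a prime. There is an effectively computable constant $C$, depending only on $r$, with the following property. Let $p>C$ be a prime and let $d\ge1$ have no prime factor congruent to $1$ modulo~$r$. Then every primitive solution $(a,b,c)$ of~\eqref{E:rrp} satisfies
\[
\max(|a|,|b|)\le\exp\exp(p^C).
\]
\end{theorem}

In particular, the equations $x^5+y^5=z^p$ and $x^7+y^7=z^p$ can be solved by a finite search for each large~$p$. The bound does not involve $d$ because we only use the factor $\phi_r(x,y)=(x^r+y^r)/(x+y)$.

\begin{theorem}\label{T:phi}
Let $r\ge5$ be a prime. There is an effectively computable constant $C=C(r)$ such that, if $p>C$ is a prime and $a,b,c$ are integers with $\gcd(a,b)=1$ and
\begin{equation}\label{E:phi}
\phi_r(a,b)=c^p\quad\text{or}\quad\phi_r(a,b)=rc^p,
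\end{equation}
then $\max(|a|,|b|)\le\exp\exp(p^C)$.
\end{theorem}

By an argument of Granville~\cite{Granville} and Heath-Brown~\cite{HB}, finiteness for prime exponents implies that the exponents admitting non-trivial solutions have density zero. We obtain an effective rate.

\begin{corollary}\label{C:density}
Let $r\ge5$ be a prime. Consider the integers $n$ such that $x^r+y^r=dz^n$ has a primitive solution with $|xy|>1$ for at least one $d$ as in Theorem~\ref{T:main}. The number of such $n\le H$ is $O(H/\log\log H)$, with an effective constant depending only on~$r$.
\end{corollary}

One expects that there are no solutions with $|xy|>1$ for large~$p$. We do not prove this; see Remark~\ref{R:limit}. It would follow from the $abc$ conjecture, and hence from Vojta's conjecture. According to~\cite[\S1.4]{Turcas}, a proof of the latter was announced in December 2026, in an archive containing statements but no proofs. Nothing below depends on that announcement.

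Effective forms of Faltings' theorem are known for some other classes of curves, for instance by modularity over totally real fields of odd degree~\cite{Alpoge}, or when the automorphism group is large compared with the Mordell--Weil rank~\cite{GFP}. We are not aware of an earlier proof, for any $r\ge5$, of an effective bound for the primitive solutions of $x^r+y^r=z^p$ that is valid for all large~$p$.

Let us describe the proof. A solution gives the point $\tau=b/a$ on the projective line punctured at the roots of $\phi_r(1,t)$, and the trivial solution gives the point~$0$. The main step (Proposition~\ref{P:covers}) produces a number field $F$ of degree $p^{O(1)}$, and coverings of the line over $F$ of rapidly growing degree, in which $0$ splits completely and $\tau$ lifts to a rational point~$P$. At each prime dividing $b$, the point $P$ is close to one of the many rational points above~$0$. A Thue--Siegel argument (Proposition~\ref{P:ineq}) then shows that $b$ is mostly composed of small prime powers, and this bounds~$b$.

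Infinite towers of curves over a number field with a completely split point were found by Frey, Kani and V\"olklein~\cite{FKV}. Keller and Pagano~\cite{KP} have recently constructed such towers over $\Q$, above curves of large genus, from the Golod--Shafarevich inequality. The usual form of that inequality is of no use here. Our geometric fundamental group has only $r-2$ generators, whereas the Galois group acting on it has at least $p-1$, and some of these come from class groups that we cannot control. Two observations overcome this. First, the Galois generators can be weighted by powers of the cyclotomic character, as in the work of Hain--Matsumoto~\cite{HM} and Kim~\cite{Kim}. Second, outside a bounded range of weights, only the generators \emph{fixed by complex conjugation} have to be counted. Their number is bounded in terms of Bernoulli numbers, so we need nothing like Vandiver's conjecture.

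The group theory combines the weighted index of Ershov and Jaikin-Zapirain~\cite{EJ} with the use of an involution, which goes back to Koch and Venkov~\cite{KV}. Proposition~\ref{P:ineq} is related to Bombieri's form of Weil's decomposition theorem~\cite{Bombieri} and to Bost's use of the arithmetic Hodge index theorem~\cite{Bost}. We prove it directly, because we need its dependence on the covering.

\section{Notation and remarks}\label{S:notation}

Fix a prime $r\ge5$. Unless stated otherwise, \emph{constant} means an effectively computable positive number depending only on~$r$. Let $\zeta$ be a primitive $r$th root of unity and put $K=\Q(\zeta)$. Throughout, $p>r$ is a prime not dividing the class number of $K$, and $L=K(\mu_p)$. We write $\chi_p$ for the $p$-adic cyclotomic character, $\omega$ for its reduction modulo $p$ or for the Teichm\"uller lift of that reduction, and $\iota\in G_\Q$ for a fixed complex conjugation. Let $S=\{p,r,\infty\}$. For a number field $F$, we denote by $G_{F,S}$ the Galois group of its maximal extension unramified outside the places above~$S$. If $\iota$ acts on an $\F_p$-vector space $M$, then $M^+$ and $M^-$ are its eigenspaces.

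Let $a,b$ be coprime integers. Recall that $\phi_r(a,b)=\prod_{i=1}^{r-1}(a+\zeta^ib)$ is positive and not divisible by $r^2$. Its prime factors other than $r$ are congruent to $1$ modulo $r$ and do not divide $a+b$. Hence Theorem~\ref{T:phi} implies Theorem~\ref{T:main}. The factors $a+\zeta^ib$ are pairwise coprime away from $r$, and they have the same valuation at the prime above~$r$. Therefore, if~\eqref{E:phi} holds, their valuations away from $r$ are multiples of $p$, and
\begin{equation}\label{E:units}
\frac{a+\zeta^ib}{a+\zeta^jb}\in\calO_K^\times\cdot K^{\times p}\qquad(1\le i,j\le r-1).
\end{equation}

We put
\[
w=r-2,\qquad g=\frac{r-1}2,\qquad T=\frac2r,\qquad R(t)=(g-1)t+g\sum_{j\ge2}t^j,\qquad R=R(T).
\]
The number $T$ is chosen so that
\begin{equation}\label{E:T}
wT>1\qquad\text{and}\qquad R=1-\frac{r-4}{r(r-2)}<1.
\end{equation}
Define integers $u_j\ge0$ by $\sum_{j\ge0}u_jt^j=(1-R(t))^{-1}$. The series $\sum u_jT^j$ converges.

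Let $M$ be a finite-dimensional $\F_p$-vector space with a decreasing filtration such that $\Fil^0M=M$ and $\Fil^jM=0$ for large~$j$. Its \emph{weighted dimension} is
\[
[M]=\sum_{j\ge0}T^j\dim\gr_jM=(1-T)\sum_{j\ge0}T^j\dim(M/\Fil^{j+1}M).
\]
Subspaces and quotients carry the induced filtrations, so that $[M]=[M']+[M/M']$. Suppose that $f_i\colon M_i\to M$ are linear maps and that $f_i$ \emph{raises the filtration by} $j_i$, meaning $f_i(\Fil^jM_i)\subset\Fil^{j+j_i}M$ for all~$j$. The second expression for the weighted dimension gives
\begin{equation}\label{E:subadd}
\Big[\sum_if_i(M_i)\Big]\le\sum_iT^{j_i}[M_i].
\end{equation}

\section{Abelian extensions of the cyclotomic field}\label{S:cyclo}

Let $\FX=H_1(G_{L,S},\F_p)$ be the Galois group of the maximal abelian extension of $L$ of exponent $p$ unramified outside~$S$. It is a module over $\Gal(L/\Q)$, an abelian group of order prime to~$p$. Let $\FX_j$ be the part on which $\Gal(L/K)$ acts by~$\omega^j$.

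\begin{proposition}\label{P:cyclo}
\begin{enumerate}[(i)]
\item[]
\item Let $m\ge3$. There is an effectively computable $p_0(r,m)>m+1$ such that, for $p>p_0(r,m)$ and $2\le j<m$, we have $\FX_j^+=0$ and $\dim\FX_j^-=g$.
\item There is a constant $C_1$ such that $\dim\FX_j^+\le C_1j^2$ for all $p$ and all $j\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $K^+$ be the real subfield of $K$, which has degree~$g$. Let $M^\pm$ be the extension of $\F_p(j)$ from $G_K$ to $G_{K^+}$ on which $\iota$ acts by $\pm1$. Then $\FX_j^\pm$ is dual to $H^1(G_{K^+,S},M^\pm)$, and $H^0(G_{K^+,S},M^\pm)=0$ for $0<j<p-1$. By Tate's Euler characteristic formula and Shapiro's lemma, it suffices to show that $H^2(G_{K,S},\F_p(j))=0$.

This group equals $H^2(G_{K,S},\Z_p(j))/p$, which is a quotient of $K_{2j-2}(\calO_K[1/r])$ by~\cite{Soule1,DF}. By the localization sequence, the order of the latter group divides $(r^{j-1}-1)\,|K_{2j-2}(\calO_K)|$. The group $K_{2j-2}(\calO_K)$ is finite, and the primes dividing its order are bounded effectively in terms of $r$ and $j$ by~\cite{Soule3,BEH}.

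(ii) We may assume $1\le j\le p-1$. Let $\mathcal S\subset L^\times/L^{\times p}$ consist of the classes whose valuations outside $S$ are divisible by~$p$. By Kummer theory, $\FX_j^+$ is dual to the $\omega^{1-j}$-part of $\mathcal S^-$. We have an exact sequence
\[
0\to\calO_{L,S}^\times/p\to\mathcal S\to\Cl(\calO_{L,S})[p]\to0.
\]
The minus part of $\calO_L^\times/p$ is $\mu_p$, and $K$ has at most $r$ primes above $pr$. So the first term contributes at most $r+1$ to the dimension. The contribution of the last term is at most the dimension of the $\omega^{1-j}$-part of $(\Cl(L)/p)^-$. This is zero for $j=1$, since $p$ does not divide the class number of~$K$.

Let $j\ge2$, and extend scalars to the unramified ring $\calO=\Z_p[\mu_{r-1}]$. The space to be bounded is the sum of the eigenspaces for the odd characters $\psi=\chi^{-1}\omega^{1-j}$, where $\chi$ runs over the $g$ primitive Dirichlet characters of conductor dividing $r$ with $\chi(-1)=(-1)^j$. The eigenspace for $\psi=\omega$ is zero. For $\psi\ne\omega$, let $s$ be the dimension of the eigenspace.

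Let $X_\infty$ be the inverse limit of the $p$-class groups in the cyclotomic $\Z_p$-extension of~$L$. This extension is totally ramified above $p$, so $X_\infty$ surjects onto the $p$-class group of~$L$. Hence $X_\infty^\psi$ needs at least $s$ generators over the Iwasawa algebra $\Lambda$ with coefficients in~$\calO$. It is a torsion module with no non-zero finite submodule \cite[Proposition~13.28]{Washington}. It is therefore the cokernel of a square matrix of size at least $s$ with entries in the maximal ideal $\mathfrak m$ of $\Lambda$, and its characteristic power series lies in~$\mathfrak m^s$. By the theorem of Mazur and Wiles~\cite{MW}, it follows that $p^s$ divides
\[
L_p(1-j,\chi\omega^j)=-(1-\chi(p)p^{j-1})\frac{B_{j,\chi}}{j}.
\]
Thus $s\le v_p(B_{j,\chi})$. The generalized Bernoulli number $B_{j,\chi}$ is non-zero, has degree less than $r$, and has logarithmic height $O_r(j\log j)$. Hence $s=O_r(j^2)$.
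\end{proof}

\begin{remark}
We have no bound like (ii) for $\FX_j^-$, which involves the class group of the real subfield of~$L$. The argument of Section~\ref{S:covers} is arranged so that none is needed.
\end{remark}

\section{A Galois cocycle attached to a solution}\label{S:cocycle}

In this section and the next, $(a,b,c)$ is a solution of~\eqref{E:phi} with $\gcd(a,b)=1$ and $a\ne0$, and $\tau=b/a$. No constant depends on the solution.

\subsection{Basic properties}
Put $\alpha_i=-\zeta^i$ for $1\le i\le r-1$, and let
\[
X=\PP^1\setminus\{\alpha_1,\dots,\alpha_{r-1}\}.
\]
This is a curve over $\Q$, with coordinate~$t$. Let $\Pi$ be the maximal pro-$p$ quotient of $\pi_1(X_\Qbar,0)$. It is generated by inertia generators $x_1,\dots,x_{r-1}$ with product $1$, and it is free of rank~$w$. Subgroups of profinite groups are always taken to be closed.

Let $\Pi=\Pi_1\supset\Pi_2\supset\cdots$ be the Zassenhaus filtration, and put $\Ff_j=\Pi_j/\Pi_{j+1}$. Thus $x\in\Pi_j$ if and only if $x-1$ lies in the $j$th power of the augmentation ideal of $\F_p[[\Pi]]$. The sum $\Ff=\bigoplus\Ff_j$ is the free restricted Lie algebra on $w$ generators, and $\dim\Ff_j\le w^j$. See \cite[Chapters~11 and~12]{DDMS} and~\cite{Quillen}.

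The base point gives an action $x\mapsto\sigma(x)$ of $G_\Q$ on~$\Pi$. If $\sigma(\alpha_i)=\alpha_{i'}$, then $\sigma(x_i)$ is conjugate to $x_{i'}^{\chi_p(\sigma)}$. So $G_K$ acts on $\Ff_j$ by the scalar $\omega^j$, and $\iota$ acts on $\Ff_1$ by $x_i\mapsto-x_{r-i}$. It follows that
\begin{equation}\label{E:signs}
\dim\Ff_1^+=g,\qquad\dim\Ff_1^-=g-1.
\end{equation}

Choose a path from $0$ to~$\tau$. The rational point $\tau$ then defines a section $\sigma\mapsto\kappa(\sigma)\sigma$ of $\Pi\rtimes G_\Q$, where $\kappa\colon G_\Q\to\Pi$ is a cocycle. It gives a second action of $G_\Q$ on $\Pi$, namely
\[
\sigma*x=\kappa(\sigma)\,\sigma(x)\,\kappa(\sigma)^{-1},
\]
which agrees with the first on each~$\Ff_j$. For $\sigma,\nu\in G_\Q$ and $\nu'=\sigma\nu\sigma^{-1}$, the cocycle relation gives
\begin{equation}\label{E:conj}
\kappa(\nu')=\kappa(\sigma)\,\sigma(\kappa(\nu))\,\nu'(\kappa(\sigma))^{-1}.
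\end{equation}

\begin{lemma}\label{L:inertia}
Let $\sigma$ belong to an inertia group at a prime $\ell\ne p,r$. Then $\sigma(x)=x$ for all $x\in\Pi$, and $\kappa(\sigma)$ is conjugate to a $p$-adic power of some $x_i^p$.
\end{lemma}

\begin{proof}
Over $\Z_\ell^{\mathrm{unr}}$, the sections $\alpha_i$ and $0$ of $\PP^1$ are pairwise disjoint. Let $\mathcal X$ be the complement of the~$\alpha_i$. By Grothendieck's specialization theorem \cite[Expos\'e~XIII]{SGA1}, $\Pi$ is the pro-$p$ fundamental group of~$\mathcal X$. Hence $\sigma$ acts trivially, and $\kappa(\sigma)$ is the image of $\sigma$ under the map induced by $\tau\colon\operatorname{Spec}\Q_\ell^{\mathrm{unr}}\to\mathcal X$. This image is trivial if $\tau$ meets no~$\alpha_i$. If $\tau$ meets $\alpha_i$ with multiplicity $n$, it is conjugate to a power of $x_i^n$, by Abhyankar's lemma. Here $n$ is the valuation of $a+\zeta^{-i}b$, which is a multiple of~$p$.
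\end{proof}

\begin{lemma}\label{L:first}
Let $n\ge1$, and suppose that $\sigma\in G_K$ fixes all $p^n$th roots of all units of~$K$. Then $\kappa(\sigma)\in\Pi_2$, and for each $i$ we have $\sigma(x_i)=f_ix_i^{\chi_p(\sigma)}f_i^{-1}$ with $f_i\in\Pi^{p^n}[\Pi,\Pi]$.
\end{lemma}

\begin{proof}
The subgroup $\Pi^{p^n}[\Pi,\Pi]$ corresponds to the curve $Z_n\subset\PP^{r-2}_K$ given by
\[
(z_1^{p^n}:\dots:z_{r-1}^{p^n})=(1-t/\alpha_1:\dots:1-t/\alpha_{r-1}),
\]
with the rational base point $(1:\dots:1)$. This curve is smooth, because at most one coordinate vanishes at any point. The numbers $(1-\zeta^{i-j})/(1-\zeta)$ are units for $i\ne j$, so $\sigma$ fixes every point of $Z_n$ above~$\alpha_i$. Hence $\sigma$ carries the inertia group generated by $x_i$ to a conjugate of it by an element of $\Pi^{p^n}[\Pi,\Pi]$. This gives the formula for $\sigma(x_i)$.

By~\eqref{E:units}, $\sigma$ also fixes the fibre of $Z_1$ above~$\tau$. This fibre is $\Pi/\Pi_2$ with the action $x\mapsto\kappa(\sigma)\sigma(x)$, so $\kappa(\sigma)\in\Pi_2$.
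\end{proof}

\subsection{The Galois action at the trivial solution}
Let $\Pi=\Pi^{(1)}\supset\Pi^{(2)}\supset\cdots$ be the lower central series. For $j\ge0$, let $G^{(j)}$ be the kernel of the action $x\mapsto\sigma(x)$ of $G_L$ on $\Pi/\Pi^{(j+1)}$. The proof of the next lemma follows~\cite{HM}. Since it takes place in characteristic zero, class groups play no part in it.

\begin{lemma}\label{L:ranks}
For all $j\ge0$, the group $\Fg_j=G^{(j)}/G^{(j+1)}$ is a free $\Z_p$-module of rank at most~$u_j$.
\end{lemma}

\begin{proof}
We have $G^{(1)}=G_{K(\mu_{p^\infty})}$, so $\Fg_0\simeq\Z_p$. For $j\ge1$, the group $\Fg_j$ embeds in the free $\Z_p$-module $\Hom(\Pi^{\mathrm{ab}},\Pi^{(j+1)}/\Pi^{(j+2)})$, on which $G_K$ acts by~$\chi_p^j$. By Lemma~\ref{L:first}, applied for all $n$, the rank of $\Fg_1$ is at most the unit rank $g-1$ of~$K$.

Fix $j\ge1$, and let $\Fn$ be the $\Q_p$-Lie algebra of the nilpotent $p$-adic Lie group $G^{(1)}/G^{(j+1)}$. Take $\sigma\in G_K$ with $\chi_p(\sigma)$ of infinite order. Its eigenspaces define a grading of $\Fn$ whose piece of degree $i$ is isomorphic to $\Fg_i\otimes\Q_p$. As a $G_K$-module, $\Fn^{\mathrm{ab}}$ is a sum of Tate twists $\Q_p(i)$ with $i\ge1$. The multiplicity of $\Q_p(i)$ is at most the dimension of the space of $G_K$-equivariant homomorphisms $G^{(1)}\to\Q_p(i)$ unramified outside $S$, by Lemma~\ref{L:inertia}. By inflation and restriction this space is $H^1(G_{K,S},\Q_p(i))$, which has dimension $g$ for $i\ge2$ by Soul\'e's theorem~\cite{Soule2}.

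So $\Fn$ is generated by at most $g-1$ elements of degree $1$ and at most $g$ elements of each degree $i\ge2$. The free associative algebra on such generators has dimension $u_j$ in degree~$j$.
\end{proof}

\subsection{A number field attached to the solution}
For $j\ge1$, put
\[
\Gamma_j=\{\sigma\in G_L:\ \kappa(\sigma)\in\Pi_j\ \text{ and }\ \sigma(x)x^{-1}\in\Pi_{j+1}\text{ for all }x\in\Pi\}.
\]
Equivalently, $\sigma$ acts trivially on $\Pi/\Pi_{j+1}$ by $x\mapsto\sigma(x)$ and on $\Pi/\Pi_j$ by $x\mapsto\kappa(\sigma)\sigma(x)$. So $\Gamma_j$ is an open normal subgroup of $G_\Q$. We have $\Gamma_1=G_L$, and
\begin{equation}\label{E:depth}
(\sigma*x)x^{-1}\in\Pi_{j+1}\qquad(\sigma\in\Gamma_j,\ x\in\Pi).
\end{equation}

Let $m\ge4$ be an integer, to be fixed in terms of $r$ in \S\ref{ss:growth}, and assume that $p>p_0(r,m)$. Let $F$ be the fixed field of $\Gamma_m$, and put $\Delta=\Gal(F/L)$.

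\begin{lemma}\label{L:F}
The extension $F/\Q$ is unramified outside $S$, and $\Delta$ is a $p$-group of order at most $p^{w^{m+2}}$. Moreover, $\Delta$ is generated by the images of a family of elements $\gamma\in\Gamma_{j(\gamma)}$ such that
\[
\iota\gamma\iota=\gamma^{-1}\qquad\text{and}\qquad\sum_\gamma T^{j(\gamma)}\le R.
\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{L:inertia}, since $x_i^p\in\Pi_p\subset\Pi_m$. The map $\sigma\mapsto(x\mapsto\sigma(x)x^{-1},\ \kappa(\sigma))$ induces an injective homomorphism
\[
\Gamma_j/\Gamma_{j+1}\hookrightarrow\Hom(\Ff_1,\Ff_{j+1})\oplus\Ff_j.
\]
As $\sum_{j<m}(w^{j+2}+w^j)\le w^{m+2}$, we obtain the bound for the order. By~\eqref{E:conj} this map is equivariant, so $G_K$ acts on $\Gamma_j/\Gamma_{j+1}$ by~$\omega^j$.

The Frattini quotient of $\Delta$ is a quotient of~$\FX$. Filter it by the images of the~$\Gamma_j$. For $2\le j<m$, the $j$th graded piece is a subquotient of $\FX_j$. By Proposition~\ref{P:cyclo}(i), it has dimension at most $g$ and $\iota$ acts on it by~$-1$. By Lemma~\ref{L:first} with $n=1$, the first graded piece is a subquotient of $\Hom(\calO_K^\times,\mu_p)$. This space has dimension $g-1$, and $\iota$ acts on it by $-1$ because it acts trivially on $\calO_K^\times/p$.

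Lift a basis of the $j$th graded piece to elements $\gamma_0\in\Gamma_j$, and put $\gamma=\gamma_0\cdot\iota\gamma_0^{-1}\iota$. Then $\gamma\in\Gamma_j$ and $\iota\gamma\iota=\gamma^{-1}$, and the class of $\gamma$ in the graded piece is twice that of~$\gamma_0$. These elements have the required properties.
\end{proof}

\section{Coverings in which the trivial solution splits}\label{S:covers}

Let $Y$ be a smooth, projective, geometrically connected curve over a number field. We say that a finite map $Y\to\PP^1$ has \emph{$p$-length at most $k$} if it is \'etale over $X$ and its geometric monodromy group has a normal series with at most $k$ factors, all of them elementary abelian $p$-groups. This section proves the following result.

\begin{proposition}\label{P:covers}
There are constants $m$ and $k_0$ with the following property. Let $p>p_0(r,m)$, and let $F$ be the field of Lemma~\ref{L:F}. For every $k\ge k_0$ there is a covering $Y\to\PP^1$ over $F$, of $p$-length at most $k$, such that
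\begin{enumerate}[(i)]
\item every point of $Y$ above $0$ is $F$-rational;
\item some point of $Y$ above $\tau$ is $F$-rational;
\item the degree of the covering is at least $p^{k^{1+1/r}}$.
\end{enumerate}
\end{proposition}

\subsection{Construction}
Let $\calN$ be the normal subgroup of $\Pi$ generated by the $x_i^p$ and by the elements $\nu(x)x^{-1}$ with $\nu\in G_F$ and $x\in\Pi$. It lies in $\Pi_m$ and is stable under both actions of~$G_\Q$. Since $G_F$ acts trivially on $\Pi/\calN$, the cocycle $\kappa$ induces a homomorphism from $G_F$ to $\Pi/\calN$. By Lemma~\ref{L:inertia} and~\eqref{E:conj}, it factors through a homomorphism
\begin{equation}\label{E:kappa}
\bar\kappa\colon G_{F,S}\to\Pi/\calN\qquad\text{with}\qquad\bar\kappa(\sigma\nu\sigma^{-1})=\sigma*\bar\kappa(\nu)\quad(\sigma\in G_\Q).
\end{equation}
For $k\ge m$, put
\[
U=\kappa(G_F)\,\calN\,\Pi_k.
\]
This is an open subgroup of $\Pi$, contained in $\Pi_m$ and stable under the action~$*$.

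Let $\Pi\rtimes G_F$ act on $\Pi/U$, with $\Pi$ acting by translation and $G_F$ acting trivially. This defines a covering $Y\to\PP^1$ over $F$ of degree $[\Pi:U]$. It has $p$-length at most $k$ because $\Pi_k\subset U$. Property (i) holds by construction. Property (ii) holds because $\kappa(\nu)\nu$ fixes the coset $U$ for all $\nu\in G_F$. It remains to bound $[\Pi:U]$ from below.

\begin{lemma}\label{L:relators}
The normal subgroup $\calN$ is generated by a family of elements $y\in\Pi_{j(y)}$ and their conjugates, where
\[
\sum_yT^{j(y)}\le\rho_m:=(r-1)T^m+w\sum_{j\ge0}u_jT^{\max(j,m)}.
\]
We have $\rho_m\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:ranks}, every subgroup of $\Fg_j$ is generated by at most $u_j$ elements. So the image of $G_F$ in $\Aut(\Pi)$ is generated by a family containing at most $u_j$ elements $\nu\in G_F\cap G^{(j)}$ for each $j\ge0$. For such $\nu$ and $1\le i\le w$, we have $\nu(x_i)x_i^{-1}\in\Pi_{\max(j,m)}$. Take these elements together with the $r-1$ elements $x_i^p\in\Pi_m$. The last assertion holds because $\sum u_jT^j$ converges.
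\end{proof}

\subsection{Two filtered modules}
Let $A=\F_p[[\Pi]]$, with augmentation ideal $I$, and let $J$ be the right ideal generated by the elements $u-1$ with $u\in U$. Put
\[
V=A/J,\qquad E=J/JI=\ker(I/JI\to V).
\]
Then $\dim V=[\Pi:U]$. Since $A$ is free over $\F_p[[U]]$, the map $u\mapsto u-1$ identifies the Frattini quotient $U/U^p[U,U]$ with~$E$.

Filter $V$ and $I/JI$ by the images of the powers $I^j$, and give $E$ the induced filtration. From now on $G_\Q$ acts on all these spaces through~$*$. The ideal $I$ is a free left $A$-module on $x_1-1,\dots,x_w-1$, so multiplication identifies $\gr_j(I/JI)$ with $\gr_{j-1}V\otimes\Ff_1$. Thus $\gr_0E=0$, and for $j\ge1$ we have equivariant exact sequences
\begin{equation}\label{E:exact}
0\to\gr_jE\to\gr_{j-1}V\otimes\Ff_1\to\gr_jV\to0.
\end{equation}
The group $G_K$ acts on each term by~$\omega^j$.

Let $\Fu_j$ be the image of $U\cap\Pi_j$ in $\Ff_j$. Put $c_j^\pm=\dim(\Ff_j/\Fu_j)^\pm$ and $c_j=c_j^++c_j^-$, so that
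\begin{equation}\label{E:index}
[\Pi:U]=p^{\sum c_j}.
\end{equation}
The graded ring $\gr A$ is the restricted enveloping algebra of $\Ff$, and $\Fu=\bigoplus\Fu_j$ is a restricted subalgebra. Choose homogeneous eigenvectors of $\iota$ forming a basis of a complement to $\Fu$ in~$\Ff$. By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials in these vectors, with exponents less than $p$, form a basis of $\gr A/\Fu\gr A$. This space surjects onto $\gr V$, and by~\eqref{E:index} it has the same dimension. The monomials therefore form a basis of $\gr V$. In particular,
\begin{equation}\label{E:PBW}
\sum_j t^j\dim\gr_jV=\prod_j\big(1+t^j+\dots+t^{(p-1)j}\big)^{c_j}.
\end{equation}

We now estimate $[E^+]-R[E^-]$ in two ways. The lower bound is pure group theory. Put
\[
\delta=\tfrac12(1-R)(wT-1),\qquad\Theta_m=(1+T^m)^{w^{m-2}/(2m)}.
\]
By~\eqref{E:T}, $\delta$ is positive and $\log\Theta_m$ grows exponentially with~$m$.

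\begin{lemma}\label{L:lower}
We have $[V]\ge\Theta_m$ and $[E^+]-R[E^-]\ge(\delta-\Theta_m^{-1})[V]$.
\end{lemma}

\begin{proof}
The number $[V]$ is the product~\eqref{E:PBW} at $t=T$. The number $v'=[V^+]-[V^-]$ is the same product with $T^j$ replaced by $-T^j$ in $c_j^-$ of the factors. For $0<x<1$ we have $0<\sum_{i<p}(-x)^i\le1$ and $\sum_{i<p}x^i\ge1+x$. Hence
\[
[V]\ge\Theta\quad\text{and}\quad0<v'\le[V]/\Theta,\qquad\text{where }\Theta=\prod_j(1+T^j)^{c_j^-}.
\]

We claim that $\Theta\ge\Theta_m$. Since $U\subset\Pi_m$, we have $c_j^-=\dim\Ff_j^-$ for $j<m$. By~\eqref{E:signs} there is a non-zero $\xi\in\Ff_1^-$. In the free associative algebra $\gr A$, the elements of degree $m-2$ commuting with $\xi$ are the multiples of $\xi^{m-2}$. We have $\xi^{m-2}\notin\Ff$ because $1<m-2<p$. So the bracket with $\xi$ embeds $\Ff_{m-2}^+$ in $\Ff_{m-1}^-$. By Witt's formula,
\[
c_{m-2}^-+c_{m-1}^-\ge\dim\Ff_{m-2}\ge\frac{w^{m-2}}{2m},
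\]
and the claim follows.

From~\eqref{E:exact} and~\eqref{E:signs} we obtain
\[
[E]=(wT-1)[V]+1,\qquad[E^+]-[E^-]=(T-1)v'+1\ge-v'.
\]
Therefore
\[
[E^+]-R[E^-]=\frac{1-R}2[E]+\frac{1+R}2\big([E^+]-[E^-]\big)\ge\delta[V]-v'.\qedhere
\]
\end{proof}

The upper bound uses the arithmetic of Sections~\ref{S:cyclo} and~\ref{S:cocycle}. Put $C_2=C_1\sum_{j\ge1}j^2T^j$.

\begin{lemma}\label{L:upper}
We have $[E^+]-R[E^-]\le\rho_m[V]+[\Fil^kE]+w^{2m+4}+C_2$.
\end{lemma}

\begin{proof}
Let $E'$ be the image of $\calN\Pi_k$ in~$E$. For $y$ as in Lemma~\ref{L:relators}, right multiplication by $y-1$ defines a map $V\to I/JI$ that raises the filtration by~$j(y)$. For $x\in\Pi$ we have
\[
x(y-1)=(xyx^{-1}-1)x\equiv xyx^{-1}-1\pmod{JI}.
\]
So the image of this map is the subspace of $E$ spanned by the conjugates of~$y$. The image of $\Pi_k$ lies in $\Fil^kE$. By~\eqref{E:subadd},
\begin{equation}\label{E:Eprime}
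[E']\le\rho_m[V]+[\Fil^kE].
\end{equation}

By~\eqref{E:kappa}, the $G_\Q$-module $E/E'$ is a quotient of $H_1(G_{F,S},\F_p)$. Let $\bar E$ be its space of coinvariants under~$\Delta$. With the elements $\gamma$ of Lemma~\ref{L:F}, the kernel of $E\to\bar E$ is $E'+\sum_\gamma(\gamma-1)E$. By~\eqref{E:depth}, the operators $\gamma^{\pm1}-1$ raise the filtration of $E$ by~$j(\gamma)$. In particular $1+\gamma^{-1}$ is invertible, so $(\gamma-1)E=(\gamma-\gamma^{-1})E$. The operator $\gamma-\gamma^{-1}$ anticommutes with~$\iota$. Hence the kernel of $E^+\to\bar E^+$ is
\[
(E')^++\sum_\gamma(\gamma-\gamma^{-1})E^-,
\]
and~\eqref{E:subadd} gives
\begin{equation}\label{E:Eplus}
[E^+]\le[E']+R[E^-]+[\bar E^+].
\end{equation}

Finally, consider the exact sequence of $\Gal(L/\Q)$-modules
\[
H_2(\Delta,\F_p)\to H_1(G_{F,S},\F_p)_\Delta\to\FX.
\]
A group of order $p^n$ has a presentation with $n(n+1)/2$ relations, so $\dim H_2(\Delta,\F_p)\le w^{2m+4}$. The space $\gr_j\bar E^+$ is a subquotient of the middle term on which $G_K$ acts by $\omega^j$ and $\iota$ acts trivially. By Proposition~\ref{P:cyclo}(ii),
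\[
\dim\gr_j\bar E^+\le w^{2m+4}+\dim\FX_j^+\le w^{2m+4}+C_1j^2.
\]
As $\sum_{j\ge1}T^j<1$, we get $[\bar E^+]\le w^{2m+4}+C_2$. Together with~\eqref{E:Eprime} and~\eqref{E:Eplus}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{P:covers}}\label{ss:growth}
The numbers $\delta$, $C_2$, $\rho_m$ and $\Theta_m$ do not depend on $p$ or~$k$. Fix $m\ge4$, depending only on $r$, such that
\[
\rho_m\le\delta/4\qquad\text{and}\qquad\delta\,\Theta_m\ge4(w^{2m+4}+C_2+1).
\]
Lemmas~\ref{L:lower} and~\ref{L:upper} give, for every $k\ge m$,
\[
[\Fil^kE]\ge\tfrac12\delta[V]-w^{2m+4}-C_2\ge1.
\]
On the other hand $2T\le4/5$, so~\eqref{E:exact} and~\eqref{E:PBW} give
\[
[\Fil^kE]\le\Big(\frac45\Big)^k\sum_j2^{-j}\dim\gr_jE\le\Big(\frac45\Big)^kw\prod_j(1-2^{-j})^{-c_j}.
\]
We take logarithms, using $\log(5/4)>1/5$ and $-\log(1-x)\le2x$ for $0\le x\le1/2$. For $k$ larger than a constant, we find
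\[
\sum_jc_j2^{-j}\ge k/10.
\]
Let $j_0$ be the largest integer with $w^{j_0}\le k/60$. Since $c_j\le w^j$ and $w\ge3$, the terms with $j\le j_0$ contribute at most $k/20$. Hence
\[
\sum_jc_j\ge2^{j_0+1}\frac k{20}\ge\frac k{20}\Big(\frac k{60}\Big)^{\log2/\log w}.
\]
As $\log2/\log w>1/r$, the right-hand side is at least $k^{1+1/r}$ once $k$ exceeds a constant~$k_0$. By~\eqref{E:index}, this proves (iii). \qed

\section{An auxiliary function on the coverings}\label{S:aux}

This section does not use equation~\eqref{E:phi}. The main feature of the following inequality is that it involves neither the height nor the genus of~$Y$.

\begin{proposition}\label{P:ineq}
Let $a,b$ be coprime integers with $|b|>|a|\ge1$, and put $\tau=b/a$ and $h=\log|b|$. Let $F\supset K$ be a number field, and let $Y\to\PP^1$ be a covering over $F$ of degree $D$ and $p$-length at most $k$, where $k\ge1$. Suppose that all the points $Q_1,\dots,Q_D$ above $0$, and one point $P$ above $\tau$, are $F$-rational. Put
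\[
\eta=2k\log p,\qquad b'=|b|/\gcd(b,p^{2k}).
\]
Then
\[
\frac1{2[F:\Q]}\sum_{\ell\text{ prime}}\big(v_\ell(b')\log\ell\big)^2\le\frac{2h(h+\eta)}D+\eta(\eta+2rh).
\]
\end{proposition}

For a place $v$ of $F$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, let $\C_v$ be a completed algebraic closure of $F_v$, and put $n_v=[F_v:\Q_v]/[F:\Q]$. Put $\theta_v=|p|_v^{2k}$ if $v\mid p$, and $\theta_v=1$ otherwise. Then $\sum_vn_v\log\theta_v^{-1}=\eta$.

\begin{lemma}\label{L:disc}
Suppose that the disc $|t-t_0|_v<\varrho$ in $\C_v$ contains no~$\alpha_i$. Then, above the disc $|t-t_0|_v<\theta_v\varrho$, the curve $Y$ is a disjoint union of $D$ sheets, each mapping isomorphically onto that disc.
\end{lemma}

\begin{proof}
For archimedean $v$ the disc is simply connected. Let $v$ be finite. Over $\C_v$, the Galois closure of $Y$ is the top of a tower of at most $k$ coverings, each \'etale over $X$ and obtained by adjoining $p$th roots of rational functions. It suffices to construct an analytic section of the Galois closure.

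Suppose that some stage has a section over a disc $|t-t_0|_v<\varrho'$, with $\varrho'\le\varrho$. Restrict to this section a function whose $p$th root is adjoined at the next stage. It has finitely many zeros and poles, all of order divisible by~$p$. It is therefore the product of the $p$th power of a rational function of $t$ and a nowhere vanishing analytic function $u$ with $u(t_0)=1$. Such a function satisfies $|u(t)-1|_v\le|t-t_0|_v/\varrho'$.

The binomial series for $u^{1/p}$ converges for $|u-1|_v<1$ if $v\nmid p$, and for $|u-1|_v<|p|_v^{p/(p-1)}$ if $v\mid p$. So the section lifts over the same disc in the first case, and over the disc of radius $|p|_v^2\varrho'$ in the second. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ineq}]
Let $v$ be a finite place dividing~$b'$. Then $|\tau|_v=|b'|_v\theta_v<\theta_v$. By Lemma~\ref{L:disc}, the point $P$ lies on one of the sheets above $|t|_v<\theta_v$, say the one through $Q_{i(v)}$. Put
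\[
\lambda_i=\sum_{v\mid b',\ i(v)=i}n_v\log|b'|_v^{-1},\qquad\Sigma=\sum_{i=1}^D\lambda_i^2,\qquad h'=\sum_{i=1}^D\lambda_i=\log b'\le h.
\]
Since $n_v\ge1/[F:\Q]$ and $\sum_{v\mid\ell}n_v=1$, we have
\begin{equation}\label{E:Sigma}
\Sigma\ge\sum_{v\mid b'}\big(n_v\log|b'|_v\big)^2\ge\frac1{[F:\Q]}\sum_\ell\big(v_\ell(b')\log\ell\big)^2.
\end{equation}
We bound $\Sigma$ from above using a real parameter $s$ that tends to infinity. In the rest of this proof, implied constants may depend on everything except~$s$. They will disappear in the limit.

\emph{The function.} Choose a basis $e_1,\dots,e_D$ of $F(Y)$ over $F(t)$ consisting of elements integral over $\calO_F[t]$. There is an integer $A_0$ such that
\begin{equation}\label{E:basis}
|e_l|_v\le\max(1,|t|_v)^{A_0}
\end{equation}
at all points of $Y(\C_v)$ with $t\ne\infty$, for every finite~$v$. The same holds up to a constant factor for archimedean~$v$. Put
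\[
m_i=\lfloor s\lambda_i\rfloor,\qquad M=\lceil s(h'+\eta)/D\rceil.
\]
We look for a non-zero function
\[
f=\sum_{\mu=0}^{M-1}\sum_{l=1}^Df_{\mu l}\,t^\mu e_l,\qquad f_{\mu l}\in F,
\]
vanishing to order at least $m_i$ at each~$Q_i$. This is a linear system in which the number of unknowns exceeds the number of equations by $MD-\sum m_i\ge s\eta$.

By Lemma~\ref{L:disc}, \eqref{E:basis} and Cauchy's inequality, the coefficient of $t^n$ in the expansion of $t^\mu e_l$ at $Q_i$ has absolute value at most $\theta_v^{-n}$ for finite $v$, and $O(1)$ for archimedean~$v$. So the equation expressing the vanishing of the $n$th coefficient of $f$ at $Q_i$ has logarithmic height at most $n\eta+O(\log s)$, where Euclidean norms are used at the archimedean places. The sum of these heights is at most $\frac12\eta s^2\Sigma+O(s\log s)$. Write $\|f\|_v=\max|f_{\mu l}|_v$. The Bombieri--Vaaler form of Siegel's lemma \cite[\S2.9]{BG} gives a non-zero solution with
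\begin{equation}\label{E:siegel}
\sum_vn_v\log\|f\|_v\le\tfrac12s\Sigma+O(\log s).
\end{equation}

\emph{Its order at $P$.} The function $f$ has at most $MD+O(1)$ poles, counted with multiplicity. Since $Y$ is geometrically connected, the order $j$ of $f$ at $P$ satisfies
\begin{equation}\label{E:order}
j\le MD-\sum_im_i+O(1)=s\eta+O(1).
\end{equation}
Let $\beta\in F^\times$ be the coefficient of $(t-\tau)^j$ in the expansion of $f$ at~$P$.

\emph{Local estimates.} Put $\varrho_v=\min(1,\min_i|\tau-\alpha_i|_v)$. Cauchy's inequality on the sheet through $P$ above $|t-\tau|_v<\theta_v\varrho_v$ gives
\begin{equation}\label{E:local}
|\beta|_v\le\varepsilon_v\,\|f\|_v\max(1,|\tau|_v)^{M+A_0}(\theta_v\varrho_v)^{-j},
\end{equation}
where $\varepsilon_v=1$ for finite $v$, and $\varepsilon_v=O(M2^M)$ for archimedean~$v$.

For $v\mid b'$ we can do better. On the sheet above $|t|_v<\theta_v$ that contains both $P$ and $Q_{i(v)}$, the function $f$ is bounded by $\|f\|_v$. There we can write $f=t^{m_{i(v)}}(t-\tau)^jf_1$ with $f_1$ analytic. The maximum principle gives $|f_1|_v\le\|f\|_v\,\theta_v^{-m_{i(v)}-j}$. Evaluating at $\tau$, we obtain
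\[
|\beta|_v\le\|f\|_v\,\theta_v^{-j}\,|b'|_v^{m_{i(v)}}.
\]
This improves~\eqref{E:local} by the factor $|b'|_v^{m_{i(v)}}$.

\emph{The product formula.} The height of $\tau$ is $h\ge\log2$, and that of $\tau-\alpha_i$ is at most $h+\log2\le2h$. Hence $\sum_vn_v\log\varrho_v^{-1}\le2rh$. The product formula for $\beta$ now gives
\[
\sum_im_i\lambda_i\le\sum_vn_v\log\|f\|_v+2hM+j(\eta+2rh)+O(\log s).
\]
The left-hand side is $s\Sigma+O(1)$. We insert~\eqref{E:siegel} and~\eqref{E:order}, divide by $s$ and let $s\to\infty$. This yields
\[
\frac\Sigma2\le\frac{2h(h+\eta)}D+\eta(\eta+2rh),
\]
and the proposition follows from~\eqref{E:Sigma}.
\end{proof}

\section{Proof of Theorems~\ref{T:main} and~\ref{T:phi} and of Corollary~\ref{C:density}}

\subsection{Proof of Theorems~\ref{T:main} and~\ref{T:phi}}
As explained in Section~\ref{S:notation}, it suffices to prove Theorem~\ref{T:phi}. Let $m$ and $k_0$ be as in Proposition~\ref{P:covers}. Let $C$ be a constant exceeding $r$, $p_0(r,m)$ and the class number of $K$, and large enough for the estimates below. Let $p>C$, and let $(a,b,c)$ satisfy~\eqref{E:phi} with $\gcd(a,b)=1$. The bound is clear if $|ab|\le1$, so by symmetry we may assume $|b|>|a|\ge1$. Put $h=\log|b|$, and suppose for a contradiction that $\log h>p^C$.

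Take $k=\lceil(\log h)^{r/(r+1)}\rceil$. Then $k\ge k_0$, and
\[
1\le\eta=2k\log p\le4(\log h)^{r/(r+1)}\log p\le h/4.
\]
Proposition~\ref{P:covers} gives a covering of degree $D\ge p^{\log h}\ge h$ to which Proposition~\ref{P:ineq} applies. The right-hand side of the inequality in that proposition is at most $3r\eta h$.

We now bound the left-hand side from below. We have $\log b'\ge h-\eta\ge3h/4$. The prime powers $\ell^{v_\ell(b')}$ not exceeding $\sqrt h$ contribute at most $\sqrt h\log\sqrt h\le h/4$ to $\log b'$. The others therefore contribute at least $h/2$, and each of them has logarithm greater than $\frac12\log h$. Hence
\[
\sum_\ell\big(v_\ell(b')\log\ell\big)^2\ge\tfrac14h\log h.
\]
It follows that $\log h\le24r[F:\Q]\,\eta$. By Lemma~\ref{L:F},
\[
(\log h)^{1/(r+1)}\le96r[F:\Q]\log p\le96r^2p^{2+w^{m+2}}.
\]
As $m$ depends only on $r$, this contradicts $\log h>p^C$ when $C$ is large enough. \qed

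\subsection{Proof of Corollary~\ref{C:density}}
Let $H$ be large, and put $y=(\frac14\log H)^{1/C}$. Suppose that $n>\sqrt H$, and that $(a,b,c)$ is a primitive solution of $x^r+y^r=dz^n$ with $|ab|>1$. Then $\phi_r(a,b)>r$, so $\phi_r(a,b)$ equals $c_1^n$ or $rc_1^n$ with $c_1\ge2$. Thus $2^n\le r\max(|a|,|b|)^{r-1}$.

If $n$ had a prime factor $p$ with $C<p\le y$, Theorem~\ref{T:phi} would give $n=O(\exp(p^C))=O(H^{1/4})$, which is impossible for large~$H$. So $n$ has no such prime factor. By the sieve of Eratosthenes and Mertens' theorem, the number of integers to be counted is at most
\[
\sqrt H+H\prod_{C<p\le y}\Big(1-\frac1p\Big)+2^y=O\Big(\frac H{\log\log H}\Big).\qed
\]

\begin{remark}\label{R:limit}
The bound for $\log\log|b|$ is a power of $[F:\Q]$. The degree enters in~\eqref{E:Sigma}, where a prime dividing $b$ may split into $[F:\Q]$ places attached to different points~$Q_i$. Since $F$ contains $\mu_p$, the argument cannot give a bound independent of~$p$, which is what would be needed to exclude non-trivial solutions altogether.
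\end{remark}

\end{document}
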